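# Bichromatic closest pair in time $n^{2-\tilde\Omega(1/\sqrt d)}$ and the Zarankiewicz problem for halfspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n$ points in $\mathbb R^d$ with $d$ fixed, the best known algorithms for exact Euclidean minimum spanning tree, bichromatic closest pair, diameter and maximum inner product take time $n^{2-\Theta(1/d)}$. We give deterministic algorithms running in time $n^{2-\tilde\Omega(1/\sqrt d)}$. We also prove that a $K_{t,t}$-free incidence graph of $n$ points and $n$ halfspaces has $O_{d,t}(n^{2-\tilde\Omega(1/\sqrt d)})$ edges. For large $t$, this saving in the exponent is optimal up to a factor $O(\log^{3/2}d)$. The proof builds on the "Forsterize, filter, and Forsterize again" method of Alman, Patel and Servedio.

## 1. Introduction

### Previous results

Yao [Yao82] gave the first subquadratic algorithms for Euclidean minimum spanning trees and related problems in every fixed dimension. Agarwal, Edelsbrunner, Schwarzkopf and Welzl [AESW91] obtained time $O(n^{2-2/(\lceil d/2\rceil+1)+\epsilon})$ for minimum spanning tree and bichromatic closest pair. The saving in the exponent has remained $\Theta(1/d)$ since then, and the same holds for diameter and maximum inner product. Saha, Xu and Ye [SXY26] review these bounds and show that, under SETH, the saving must tend to zero as $d$ grows. They do not determine the rate.

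The corresponding combinatorial problem asks how many incidences (containments) $n$ points and $n$ halfspaces can have if their incidence graph is $K_{t,t}$-free. Improving on [FPSSZ17], Chan and Har-Peled [CH23] proved the bound $O_{d,t}(n^{2-2/(\lfloor d/2\rfloor+1)})$, which is tight for $d=5$.

The known lower bound comes from point–hyperplane incidences. For a suitable $t=t(q)$, there are $K_{t,t}$-free configurations in $\mathbb R^q$ with $\Omega_q(n^{2-4/q})$ such incidences [ST22]. Rewriting $\langle a,x\rangle=b$ as $(\langle a,x\rangle-b)^2\le0$ turns hyperplanes into halfspaces in dimension $q(q+3)/2$ [Eri96]. This gives $n^{2-O(1/\sqrt d)}$ incidences. So the true saving was only known to lie between orders $1/d$ and $1/\sqrt d$.

### New results

For $d\ge2$, put
$$\varepsilon_d=\frac{\alpha}{\sqrt d\,\log^{3/2}d},$$
where $\alpha>0$ is a sufficiently small absolute constant.

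**Theorem 1.** For every fixed $d$, the following can be computed exactly for $n$ points in $\mathbb R^d$, in deterministic time $O_d(n^{2-\varepsilon_d})$ on the real RAM:

- the bichromatic minimum or maximum inner product;
- a bichromatic closest pair;
- the diameter;
- a Euclidean minimum spanning tree.

**Theorem 2.** If $n$ points and $n$ halfspaces in $\mathbb R^d$ have $pn^2$ incidences, then their incidence graph contains a complete bipartite subgraph with $\Omega_d(p^{1/\varepsilon_d}n^2)$ edges. In particular, a $K_{t,t}$-free incidence graph has $O_d(t^{\varepsilon_d}n^{2-\varepsilon_d})$ edges.

With the construction above, Theorem 2 shows that the saving in the Zarankiewicz exponent is $\tilde\Theta(1/\sqrt d)$ for $t\ge t(d)$.

Theorem 1 reaches a related barrier. Since $\langle a,b\rangle^2=\langle a\otimes a,b\otimes b\rangle$, a saving of $\omega(1/\sqrt d)$ for minimum inner product would give a saving of $\omega(1/d)$ for Hopcroft's problem. The best known saving there is $\Theta(1/d)$ [SXY26].

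Both theorems improve the known exponents only for large $d$. The proof gives no explicit bound on the constants hidden in $O_d$.

### Method

Alman, Patel and Servedio [APS26] learn functions of halfspaces as follows. A Forster transform forces some points to have a margin. A lucky random guess turns that margin into a filter of cost $2^{\tilde O(\sqrt d)}$ rather than $2^{d}$. The surviving points are then Forsterized again.

We use this scheme to filter *pairs* of points and halfspaces. Lemma 5 is our filtering step, with a guess of $\tilde O(\sqrt d)$ neighbours in place of their Gaussian guess. The new difficulty is that the pairs we must keep have no margin at all.

A smooth model explains the exponent. Suppose the points lie on a manifold and the hyperplanes support it. If the manifold has dimension below $k$, we can partition it as we would $\mathbb R^k$. Otherwise each point of contact imposes $k$ linear conditions, because a supporting hyperplane contains the tangent space. About $d/k$ contacts should then determine the hyperplane. The two cases balance at $k\approx\sqrt d$. Section 5 constructs substitutes for tangent spaces in arbitrary finite sets.

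This balance resembles the disjointness protocol of [BFS86] and dimension counts for neighbourly embeddings [KW08]. Passing to a "spread" instance is a density-increment argument, as in [KLM24]. We state spreadness in the entropy form of hypercontractivity [CC09].

## 2. Tools

Logarithms are natural, and all distributions are finitely supported. We write $I$, $\mathrm{Ent}$ and $\mathrm{KL}$ for mutual information, entropy and relative entropy. The marginals of $\rho$ are $\rho_1,\rho_2$, and $P_S$ is the orthogonal projection onto $S$. By data processing, every event $F$ satisfies
$$\rho(F)\log\frac1{\sigma(F)}\le \mathrm{KL}(\rho\|\sigma)+\log2.\tag{1}$$

We use five known results.

**(F) Forster transform** [Bar98, For02, HKLM20]. Suppose a random nonzero $X\in\mathbb R^d$ lies in each linear hyperplane with probability less than $1/d$. Then for some invertible $G$, the unit vector $GX/|GX|$ has second moment matrix $\mathrm{Id}/d$.

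**(P) Partition theorem** [Mat92]. Fix $q\ge2$ and let $2\le b<n$. Any $n$ points in $\mathbb R^q$ can be partitioned into classes with sizes in $[b,2b)$, each enclosed in a relatively open, possibly unbounded simplex, so that every hyperplane crosses $O_q((n/b)^{1-1/q})$ simplices. Here "crosses" means "meets but does not contain". For bounded $n/b$, the partition can be computed deterministically in $O(n)$ time.

**(S) Sampling** [VC71]. Consider the subsets of $\mathbb R^d$ defined by a bounded number of polynomial inequalities of bounded degree. For every $\xi>0$ there is a sample size, independent of the distribution, such that with probability at least $0.9$ an i.i.d. sample of that size or larger estimates the measures of all these sets to within $\xi$.

**(C) Centerpoints** [Mat02]. Every finite nonempty multiset in $\mathbb R^j$ has a point $p$ in its convex hull such that each closed halfspace containing $p$ contains at least a $1/(j+1)$ fraction of the multiset.

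**(L) Lieb–Tropp inequality** [Tro12]. For independent random symmetric matrices $A_i$ and a fixed symmetric $B$,
$$\mathbb E\operatorname{tr}\exp\Big(B+\sum A_i\Big)\le\operatorname{tr}\exp\Big(B+\sum\log\mathbb Ee^{A_i}\Big).$$

A halfspace *splits* a set if it contains some but not all of it.

**Lemma 3.** Let $q\ge2$. A finite family of points in $\mathbb R^q$ with probability weights can be partitioned into at most $s$ classes so that the classes split by any halfspace have total weight at most $K_qs^{-1/q}$. The constant $K_q$ depends only on $q$.

*Proof.* We may assume $s$ is large. For large $N$, replace each point of weight $\omega$ by $\lfloor N\omega\rfloor+1$ distinct copies. Place them so close to the original that every halfspace dichotomy of the original points extends to the copies. Apply (P) with between $s/8$ and $s/2$ classes.

Join each original point to the classes containing its copies. By shifting copies around cycles, we can make this bipartite graph a forest without changing class sizes or adding edges. Fewer than $s/2$ points then belong to several classes, and we make each of these a singleton class.

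Every other class has weight $O(1/s)$. It can be split only if the corresponding hyperplane crosses its simplex. ∎

## 3. Spread distributions

Fix $D\ge2$ and set
$$k=\lceil C\sqrt D\,\log^{3/2}D\rceil,$$
where $C$ is a sufficiently large absolute constant.

Let $\mu,\nu,\pi$ be distributions on finite sets $\mathcal X$, $\mathcal W$ and $\mathcal X\times\mathcal W$. Call $(\pi;\mu,\nu)$ **$(c,\gamma)$-spread** if every distribution $\rho$ on the support of $\pi$ satisfies
$$(1-c)\big(\mathrm{KL}(\rho_1\|\mu)+\mathrm{KL}(\rho_2\|\nu)\big)\le\mathrm{KL}(\rho\|\pi)+\gamma.$$
A *rectangle* is a set $A\times B\subseteq\mathcal X\times\mathcal W$.

**Lemma 4.** Let $(\pi;\mu,\nu)$ be $(c,\gamma)$-spread, with $0<c<1/(10k)$.

**(a)** For every event $F$ of positive probability, $(\pi(\cdot\mid F);\mu,\nu)$ is $(c,\gamma+\log(1/\pi(F)))$-spread.

**(b)** A disjoint union of at most $s$ rectangles with $(\mu\times\nu)$-measure at most $\beta$ has $\pi$-measure at most $e^\gamma s^c\beta^{1-c}$.

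**(c)** Let $c<c'<1/(10k)$. There is a distribution $\pi'$ on the support of $\pi$ such that $(\pi';\pi'_1,\pi'_2)$ is $(c',0)$-spread and
$$\mathrm{KL}(\pi'_1\|\mu)+\mathrm{KL}(\pi'_2\|\nu)\le\gamma/(c'-c).$$
Moreover, $(X,W)\sim\pi'$ satisfies
$$I(Z;X)\le \frac{I(Z;W)}{5k}\quad\text{for every Markov chain }X-W-Z,\tag{2}$$
and the same holds with $X$ and $W$ exchanged.

**(d)** Every $A_0\subseteq\mathcal X$ with $\pi_1(A_0)\ge\beta>0$ has a subset $A$ such that, under $\pi(\cdot\mid X\in A)$, every function $Q$ of $X$ satisfies
$$I(Q;W)\le\frac{\mathrm{Ent}(Q)}{5k}.\tag{3}$$
The mass $\pi_1(A)$ has a positive lower bound depending only on $k,\gamma,\beta$.

*Proof.* (a) For $\rho$ supported on $F$, we have $\mathrm{KL}(\rho\|\pi)=\mathrm{KL}(\rho\|\pi(\cdot\mid F))+\log(1/\pi(F))$.

(b) Taking $\rho=\pi(\cdot\mid A\times B)$ gives $\pi(A\times B)\le e^\gamma(\mu(A)\nu(B))^{1-c}$. Sum over the rectangles and use concavity.

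(c) Let $\pi'$ maximize
$$\Phi(\rho)=(1-c')\big(\mathrm{KL}(\rho_1\|\mu)+\mathrm{KL}(\rho_2\|\nu)\big)-\mathrm{KL}(\rho\|\pi).$$
Spreadness and $\Phi(\pi')\ge\Phi(\pi)\ge0$ give the bound on the marginals.

Define $\Phi'$ like $\Phi$, using $(\pi';\pi'_1,\pi'_2)$ in place of $(\pi;\mu,\nu)$. On the simplex of distributions on the support of $\pi'$, the difference $\Phi-\Phi'$ is linear. Both functions are stationary at the interior point $\pi'$, so the difference is constant. Hence $\Phi'\le\Phi'(\pi')=0$, which is the claimed spreadness.

Apply this to the law of $(X,W)$ given $Z=z$ and average over $z$. This gives $(1-c')(I(Z;X)+I(Z;W))\le I(Z;X,W)$. For a Markov chain $X-W-Z$ the right side is $I(Z;W)$, and (2) follows.

(d) For $A\subseteq A_0$ of positive mass, put $\rho=\pi(\cdot\mid X\in A)$ and
$$\Psi(A)=\mathrm{KL}(\rho_1\|\mu)+\mathrm{KL}(\rho_2\|\nu)-\Big(1+\frac1{5k}\Big)\log\frac1{\pi_1(A)}.$$
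Choose $A$ to maximize $\Psi$. Since $c/(1-c)\le1/(9k)$, spreadness gives
$$-2\log\frac1\beta\le\Psi(A_0)\le\Psi(A)\le2\gamma-\Big(\frac1{5k}-\frac1{9k}\Big)\log\frac1{\pi_1(A)}.$$
This bounds $\pi_1(A)$ from below. The weighted average of $\Psi$ over the level sets of $Q$ in $A$ equals $\Psi(A)+I(Q;W)-\mathrm{Ent}(Q)/(5k)$. Maximality gives (3). ∎

## 4. Filtering in Forster position

In Forster position, a vector has average squared projection $k/d$ onto any fixed $k$-dimensional subspace. The next lemma shows that if a subspace depending on $X$ avoids this margin, then some filter $Z$ violates (2).

**Lemma 5.** Let $k\le d\le D$, and let $(X,W)$ satisfy (2). Let $v(W)\in\mathbb R^d$ be a unit vector with second moment $\mathrm{Id}/d$, and let $P_X$ be an orthogonal projection of rank $k$. Then
$$\mathbb E|P_Xv(W)|^2>\frac k{20d}.$$

*Proof.* Suppose not. Put $\tau=\lceil10\log d\rceil$ and $m=\lceil20\tau^2(d/k)\log d\rceil$. Our choice of $C$ ensures $m\le k$.

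Let $Z_0$ be the point nearest to $v(W)$ in a $1/(100d)$-net of the sphere of size at most $(1+200d)^d$. Rounding changes squared projections by at most $1/(50d)$. Therefore
$$\mathbb E|P_XZ_0|^2\le0.07\,k/d,\qquad \mathbb E|P_xZ_0|^2\ge0.98\,k/d\quad\text{for each fixed }x.$$

Given $Z_i$, use fresh randomness to draw $X_1,\dots,X_m$ independently from the law of $X$ given $Z_i$. Then draw $Z_{i+1}$ from the posterior law of $Z_i$ given $X_1,\dots,X_m$. All the $Z_i$ have the same law, and each $(X_j,Z_{i+1})$ is distributed as $(X,Z_i)$.

*The information decreases quickly.* By (2), data processing and conditional independence,
$$I(Z_{i+1};X)\le\frac{I(Z_{i+1};W)}{5k}\le\frac{I(X_1,\dots,X_m;Z_i)}{5k}\le\frac m{5k}I(X;Z_i)\le\frac15I(X;Z_i).$$
Hence $I(Z_\tau;X)\le d^{-9}\log(1+200d)<1/(2d^2)$.

*The projection grows slowly.* Let $\theta_i=\mathbb E|P_XZ_i|^2$, $\bar P=\mathbb E[P_X\mid Z_i]$ and $\lambda=1-e^{-1/\tau}$. Conditionally on $Z_i$,
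$$\log\mathbb Ee^{-P_{X_j}/\tau}=\log(\mathrm{Id}-\lambda\bar P)\preceq-\lambda\bar P.$$
By (L) and Jensen's inequality, the largest eigenvalue of $m\lambda\bar P-\tau^{-1}\sum_jP_{X_j}$ has expectation at most $\log d$.

Evaluate this quadratic form at $Z_{i+1}$. Since $X$ and $Z_{i+1}$ are independent given $Z_i$, we obtain $m\lambda\theta_{i+1}-m\theta_i/\tau\le\log d$. As $\tau\lambda\ge e^{-1/\tau}$, this gives
$$\theta_{i+1}\le e^{1/\tau}\Big(\theta_i+\frac{\tau\log d}m\Big),\qquad\text{so}\qquad\theta_\tau\le e\Big(\theta_0+\frac{\tau^2\log d}m\Big)\le0.33\,\frac kd.$$

The function $|P_xz|^2$ takes values in $[0,1]$. So the law of $(X,Z_\tau)$ has total variation distance at least $k/(2d)$ from the product of its marginals. Pinsker's inequality gives $I(Z_\tau;X)\ge1/(2d^2)$, a contradiction. ∎

## 5. Spread distributions avoid sparse halfspace relations

Call $E\subseteq\mathcal X\times\mathcal W$ a **$d$-dimensional relation** if vectors in $\mathbb R^d$ can be assigned to the elements so that $E=\{(x,w):\langle x,w\rangle<0\}$. We identify elements with their vectors and allow repetitions. The intersection of $E$ with a rectangle is again $d$-dimensional, since we can assign the zero vector to the other elements.

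**Theorem 6.** Let $d\le D$, $0<c<1/(10k)$, $\gamma\ge0$ and $\eta>0$. There is $\beta>0$ such that, for every $(c,\gamma)$-spread triple and every $d$-dimensional relation $E$,
$$(\mu\times\nu)(E)\le\beta\quad\Longrightarrow\quad\pi(E)\le\eta.$$

*Proof.* We use induction on $d$, simultaneously for all $c,\gamma,\eta$.

Suppose first that $d\le k$. Apply Lemma 3 in $\mathbb R^k$ to $(\mathcal W,\nu)$. Consider the pairs $(x,w)$ such that $x$ is related to some member of the class of $w$. They include $E$ and form at most $s$ disjoint rectangles, of total product measure at most $\beta+K_ks^{-1/k}$. Since $c<(1-c)/k$, Lemma 4(b) gives the claim for $s$ large and then $\beta$ small.

Now let $d>k$, and suppose there is a sequence of instances with $\pi(E)>\eta$ and $(\mu\times\nu)(E)\to0$. Asymptotic notation and the word "eventually" refer to this sequence. Implied constants may depend on parameters already fixed, but never on the instance. The letters $\eta,\beta$ are now free for reuse. Subspaces and hyperplanes in this proof pass through the origin.

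### Step 0. Normalization

Condition on $E$, apply Lemma 4(a) and (c), and rename the resulting triple and exponent. Now $\pi$ is supported on $E$, has marginals $\mu,\nu$, is $(c,0)$-spread, and satisfies (2) in both directions. By (1), we still have $(\mu\times\nu)(E)=o(1)$. Discard elements of mass zero, so that all vectors are nonzero.

For a hyperplane $H$, the relation $E\cap\{w\in H\}$ is $(d-1)$-dimensional and has $\pi$-measure $\nu(H)$. By induction and symmetry,
$$\sup_H\nu(H)=o(1),\qquad\sup_H\mu(H)=o(1).\tag{4}$$
Apply (F) to $\mu$, replacing $x$ by $Gx/|Gx|$ and $w$ by $G^{-\mathsf T}w$. This preserves $E$. From now on $|x|=1$ and $\mathbb EXX^{\mathsf T}=\mathrm{Id}/d$.

### Step 1. Many neighbourhoods robustly span all but $k$ dimensions

Let $\Sigma_w=\mathbb E_\pi[XX^{\mathsf T}\mid W=w]$. Let $\mathcal G$ be the set of $w$ for which $\Sigma_w$ has fewer than $k$ eigenvalues below $1/(40d)$.

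Apply Lemma 5 with the two sides exchanged, projecting onto the bottom $k$ eigenvectors of $\Sigma_w$. It gives $k/(20d)<k/(40d)+\nu(\mathcal G)$. Hence $\nu(\mathcal G)=\Omega(1)$.

### Step 2. Approximation by a hyperplane gives approximation by small subspaces

**Claim A.** *Fix $\eta>0$. Eventually, for every hyperplane $H$ there is a family $\mathcal S$ of $O(1)$ subspaces of dimension at most $k$ such that*
$$\nu\Big\{w\in\mathcal G:\ \min_{S\in\mathcal S}\operatorname{dist}(w,S)>\eta\operatorname{dist}(w,H)\Big\}\le\eta.$$

Write $H=z^\perp$ with $|z|=1$. Put $h(w)=|\langle z,w\rangle|$, $\theta=1/(400d)$ and $K=1+4/\theta$.

A unit vector farther than $\theta$ from both $\pm z$ has $|P_Hx|\ge\theta/2$. Partition these vectors into $O(1)$ sets $U_i$ of diameter at most $\theta/4$. For each $i$, there is $u_i\in H$ of norm $4/\theta$ with $\langle x,u_i\rangle\ge1$ on $U_i$. Put $w^{(i)}=P_Hw-h(w)u_i\in H$. For $x\in U_i$,
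$$\langle x,w^{(i)}\rangle\le\langle x,w\rangle\le\langle x,w^{(i)}\rangle+Kh(w).$$
Thus $E_i=\{(x,w):x\in U_i,\ \langle x,w^{(i)}\rangle<0\}$ is a $(d-1)$-dimensional relation containing $E\cap(U_i\times\mathcal W)$.

Let $B_i$ be the set of $w$ whose $E_i$-neighbourhood has $\mu$-measure at most $\beta$. Then $E_i\cap(\mathcal X\times B_i)$ has product measure at most $\beta$. By induction, we can fix $\beta>0$ so that these sets have total $\pi$-measure at most $\eta\theta/3$. Also, all but $o(1)$ of the $w$ have an $E$-neighbourhood of measure at most $\beta/2$.

Consider a pair $(x,w)\in E$ outside these exceptions, with $x\in U_i$. The points $r\in U_i$ satisfying $0\le\langle r,w\rangle\le Kh(w)$ have $\mu$-measure at least $\beta/2$.

Let $R$ consist of $\pm z$ and a random sample from $\mu$ of sufficiently large constant size. Put $R_w=\{r\in R:|\langle r,w\rangle|\le Kh(w)\}$, which always contains $\pm z$. For some outcome of the sample,
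$$\pi\{\operatorname{dist}(X,R_W)>\theta\}\le\eta\theta.$$
By Markov's inequality, outside a set of $w$ of measure at most $\eta$, this event has conditional probability at most $\theta$ given $W=w$.

Take such a $w\in\mathcal G$, and let $\Lambda_w=\sum_{r\in R_w}rr^{\mathsf T}$. For every unit vector $v$,
$$v^{\mathsf T}\Sigma_wv\le\theta+\big(\sqrt{v^{\mathsf T}\Lambda_wv}+\theta\big)^2\le2\theta+2v^{\mathsf T}\Lambda_wv.$$
So $\Lambda_w$ has fewer than $k$ eigenvalues below $1/(100d)$. Let $S$ be the span of the corresponding eigenvectors. It depends only on $R_w$, so it has $O(1)$ possible values. Moreover,
$$\operatorname{dist}(w,S)^2\le100d\,w^{\mathsf T}\Lambda_ww\le100d\,|R|K^2h(w)^2.$$

Finally, approximate the direction of $w-P_Sw$ by a vector from a sufficiently fine fixed net of the sphere, and add that vector to $S$. The distance drops to at most $\eta h(w)$. This proves Claim A.

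### Step 3. A bounded family of hyperplanes competes with all hyperplanes

**Claim B.** *For every $\delta>0$ and every instance, there is a family $\mathcal H_\delta$ of $O_\delta(1)$ hyperplanes such that $h_\delta(w)=\min_{H\in\mathcal H_\delta}\operatorname{dist}(w,H)$ satisfies*
$$\nu\{h_\delta(w)>d\,|\langle u,w\rangle|\}\le\delta\quad\text{for every unit vector }u.$$

By (S), choose a sample $R$ from $\nu$ that meets every set of measure greater than $\delta$ defined by one quadratic inequality. For each subset of at most $d-1$ points of $R$, put a hyperplane containing it into $\mathcal H_\delta$.

Suppose $\langle u,r\rangle\ne0$ for all $r\in R$, and write $r/\langle u,r\rangle=u+v_r$ with $v_r\perp u$. Choose $b\subseteq R$ so that $(v_i)_{i\in b}$ is a maximum-volume basis of the span of the $v_r$. Then $|b|\le d-1$, and Cramer's rule gives $v_r=\sum_{i\in b}\lambda_iv_i$ with $|\lambda_i|\le1$. Hence
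$$\Big|(u+v_r)-\sum_{i\in b}\lambda_i(u+v_i)\Big|=\Big|1-\sum_{i\in b}\lambda_i\Big|\le d.$$
So one $H\in\mathcal H_\delta$ satisfies $\operatorname{dist}(r,H)\le d|\langle u,r\rangle|$ for all $r\in R$. Since $\mathcal H_\delta$ is finite, continuity extends this to every unit $u$.

The set $\{w:\operatorname{dist}(w,H)>d|\langle u,w\rangle|\}$ misses $R$, so it has measure at most $\delta$. This proves Claim B.

### Step 4. Tangent spaces

Call a sequence of functions $\varphi:\mathcal W\to[0,\infty)$ **thin** if, for every constant $K$,
$$\sup_{|u|=1}\nu\{|\langle u,w\rangle|\le K\varphi(w)\}=o(1).$$
The zero function is thin by (4), and sums of thin functions are thin. By Claim B and (4), $\delta h_\delta$ is thin whenever $\delta\to0$ along the sequence.

Let $j$ be the largest integer for which, along some subsequence, there are a thin $\varphi$ and $j$-dimensional subspaces $T_x$ such that
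$$F=\{W\in\mathcal G,\ |P_{T_X}W|\le\varphi(W)\}$$
has $\pi$-measure $\Omega(1)$. Step 1 shows that $j=0$ qualifies. Pass to a subsequence attaining the maximum.

*We claim that $j<k$.* Otherwise, shrink each $T_x$ to dimension $k$. Condition on $F$ and apply Lemma 4(a) and (c). This gives $\pi'$ supported on $F$, satisfying (2), with $\mathrm{KL}(\pi'_2\|\nu)=O(1)$. By (1) and (4), (F) applies to $\pi'_2$.

Scale the resulting map $G$ to have operator norm one. Let $u$ be its top right singular vector, so that $|Gw|\ge|\langle u,w\rangle|$. On $F$,
$$\operatorname{dist}\Big(\frac{GW}{|GW|},\,G(T_X^\perp)\Big)\le\frac{\varphi(W)}{|\langle u,W\rangle|}.$$
By thinness and (1), the right side tends to zero in $\pi'$-probability. The left side is at most one, so its mean square tends to zero. Since $G(T_X^\perp)$ has codimension $k$, this contradicts Lemma 5.

By compactness of the Grassmannian, we can restrict $F$ to an event of measure $\Omega(1)$ on which $\|P_{T_X}-P_T\|\le1/2$ for a single $j$-dimensional subspace $T$. Let $\sigma$ be $\pi$ conditioned on that event. Then $\sigma\le O(1)\pi$, and $(\sigma;\mu,\nu)$ is $(c,O(1))$-spread.

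**Claim C.** *For every $\eta>0$ there is $\delta>0$ such that, eventually, every choice of unit vectors $y_x\in T^\perp$ satisfies*
$$\sigma\{|\langle y_X,W\rangle|\le\delta h_\delta(W)\}\le\eta.$$

Otherwise this event has probability greater than $\eta$ along a subsequence with $\delta\to0$. Since $|P_{T_X}y_X|\le1/2$, the space $T'_X=T_X+\mathbb Ry_X$ has dimension $j+1$. On the event,
$$|P_{T'_X}W|\le2|P_{T_X}W|+2|\langle y_X,W\rangle|\le2\varphi(W)+2\delta h_\delta(W).$$
The last function is thin, which contradicts the maximality of $j$.

### Step 5. A bounded message predicts all signs on $T^\perp$

**Claim D.** *Fix $\eta>0$. Eventually there are a function $V$ on $\mathcal W$ with $O(1)$ values and a predictor $g$ such that*
$$\mathbb E_{X\sim\sigma_1}\ \max_{y\in T^\perp}\ \sigma\big(g(y,V(W))\ne\mathbf 1[\langle y,W\rangle<0]\ \big|\ X\big)\le\eta.$$

Take $\delta$ from Claim C for $\eta/3$. Apply Claim A, with a sufficiently small parameter, to each member of $\mathcal H_\delta$. Recall that $\sigma_2\le O(1)\nu$ and that $\sigma_2$ is supported on $\mathcal G$. We obtain subspaces $S(w)$ of dimension at most $k$, taking $J=O(1)$ values, such that
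$$\sigma\{\operatorname{dist}(W,S(W))>\delta h_\delta(W)\}\le\eta/3.$$

For each value $S$, apply Lemma 3 in $\mathbb R^k$ to the points $P_Sw$, weighted by $\nu(\cdot\mid S(w)=S)$. This partitions $\mathcal W$ into at most $Js$ classes. Let $V(w)$ be the class of $w$. Choose a representative $w_v$ of each class $v$, and set
$$g(y,v)=\mathbf 1[\langle y,P_{S(w_v)}w_v\rangle<0].$$

It suffices to bound the error for an arbitrary choice of unit vectors $y_x\in T^\perp$. Except with probability $2\eta/3$, the numbers $\langle y_X,W\rangle$ and $\langle y_X,P_{S(W)}W\rangle$ have the same sign. In that case an error requires the halfspace $\{\langle y_X,\cdot\rangle<0\}$ to split the projected class of $W$.

The pairs for which this happens form at most $Js$ disjoint rectangles, of total product measure at most $K_ks^{-1/k}$. By Lemma 4(b), their $\sigma$-measure is at most $\eta/3$ for a large constant $s$. This proves Claim D.

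### Step 6. The contradiction

We will make $V(W)$ nearly independent of $X$, so that $X$ rarely lies in a small set predicted from $V(W)$. This will force $P_TX$ into a small polyhedron depending on $W$, contradicting (3).

*Constants.* Choose the following in order. They depend only on $k$ and $d$.

- An integer $M$ such that, with $m=\lceil k\log(2M)\rceil$, we have $mK_k\le M$ and $0.8\log(M/2)-\log2>0.4\log M$.
- A sample size $N_0$ from (S), with accuracy $1/(2M)$, for sets defined by at most $m$ affine inequalities.
- $\xi=1/(20(2^{N_0}+1))$, and a sample size $N\ge N_0$, with accuracy $\xi$, for sets defined by one inequality of degree at most two.
- $L=2^N(N+1)$ and $\eta=1/(20(2L+1))$.

*Localization.* Apply Claim D with $\eta/2$. For a set of $x$ of $\sigma_1$-measure at least $1/2$, the prediction error given $X=x$ is at most $\eta$ for every $y\in T^\perp$.

Since $V$ has $O(1)$ values, this set has a subset $A_0$ of measure $\Omega(1)$ on which the laws of $V(W)$ given $X=x$ are pairwise within total variation $\eta$. Apply Lemma 4(d) to obtain $A\subseteq A_0$, and put $\rho=\sigma(\cdot\mid X\in A)$.

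From now on $(X,W)\sim\rho$, and $X'\sim\rho_1$ is independent of this pair. We have three properties:

1. Inequality (3) holds.
2. For every $y\in T^\perp$, the prediction error is at most $\eta$, both conditionally on any value of $X$ and unconditionally.
3. The laws of $(X,V(W))$ and $(X',V(W))$ are within total variation $\eta$.

*Samples.* Since $\rho\le O(1)\pi$, we have $(\rho_1\times\rho_2)(E)=o(1)$. Draw a sample $R$ of size $N$ from $\rho_1$, and let $R_0$ be its first $N_0$ points. Call $w$ *clean* if $\langle r,w\rangle\ge0$ for all $r\in R$. Fix an outcome for which both sampling guarantees hold and $W$ is clean with probability $1-o(1)$.

Write $\bar x=P_Tx$. Let $\mathcal P$ contain one centerpoint of each nonempty submultiset of $\bar R_0$, so that $|\mathcal P|\le2^{N_0}$.

*Lower envelopes.* Let $\mathcal A\subseteq T$ be the affine hull of $\bar R$. A *basis* is a subset $b\subseteq R$ whose projections form an affine basis of $\mathcal A$. Let $\ell_{b,w}$ be an affine function on $T$ with $\ell_{b,w}(\bar r)=\langle r,w\rangle$ for $r\in b$.

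If $\bar x\in\mathcal A$, write $\bar x=\sum_{r\in b}\lambda_r\bar r$ with $\sum\lambda_r=1$, and put $y_b(x)=x-\sum\lambda_rr$. Then
$$y_b(x)\in T^\perp,\qquad\langle y_b(x),w\rangle=\langle x,w\rangle-\ell_{b,w}(\bar x).\tag{5}$$

For $p\in\mathcal P$, minimize $\sum_{r\in R}\lambda_r\langle r,w\rangle$ over convex combinations with $\sum\lambda_r\bar r=p$. This linear program is feasible and bounded, so it has a basis that is both primal and dual feasible. That is, some basis $b$ satisfies
$$p\in\operatorname{conv}\bar b,\qquad\langle y_b(r),w\rangle\ge0\quad\text{for all }r\in R.$$
Take the first such basis in a fixed order, and call its function $\ell_{p,w}$. If $w$ is clean, then $\ell_{p,w}(p)\ge0$.

*The point $X$ is rarely below the envelope.* Define
$$\mathcal B_w=\{x:\bar x\notin\mathcal A\}\ \cup\ \bigcup_{p\in\mathcal P}\{x:\langle x,w\rangle<\ell_{p,w}(\bar x)\}.$$
Each set in this union misses $R$ and is defined by one inequality of degree at most two. Hence $\rho_1(\mathcal B_w)\le(2^{N_0}+1)\xi=1/20$.

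By (5), membership of $x$ in $\mathcal B_w$ is determined by $x$ and at most $L$ bits $\mathbf 1[\langle y,w\rangle<0]$. Here $y$ ranges over the vectors $y_b(r)$ and $y_b(x)$, none of which depends on $w$.

Replacing these bits by their predictions gives a test that depends only on $(x,V(w))$. By property 2, it errs with probability at most $L\eta$, both on $(X,W)$ and on $(X',W)$. By property 3,
$$\Pr[X\in\mathcal B_W]\le\Pr[X'\in\mathcal B_W]+(2L+1)\eta\le0.1.$$
Recall that $\langle X,W\rangle<0$ always. So eventually, with probability at least $0.8$,
$$W\text{ is clean and }\ell_{p,W}(\bar X)<0\text{ for every }p\in\mathcal P.\tag{6}$$

*A small polyhedron.* Fix a clean $w$ and start with all of $\bar R_0$. Take the centerpoint $p\in\mathcal P$ of the remaining points, and delete those with $\ell_{p,w}\ge0$. Since $\ell_{p,w}(p)\ge0$ and $\dim T<k$, this deletes at least a $1/k$ fraction. After at most $m$ rounds, at most a $1/(2M)$ fraction remains.

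Let $C_w\subseteq T$ be the intersection of the sets $\{\ell_{p,w}<0\}$ used in these rounds. Put $C_w=\emptyset$ if $w$ is not clean. The guarantee for $R_0$, together with (6), gives
$$\Pr[\bar X\in C_w]\le1/M\ \text{ for every fixed }w,\qquad\Pr[\bar X\in C_W]\ge0.8.$$

Apply Lemma 3 in $\mathbb R^k$ to the points $\bar x$, with weights $\rho_1$ and $s=M^{2k}$. Let $Q$ be the class of $X$. The event that this class meets $C_W$ has probability at least $0.8$. If $Q$ and $W$ were independent, its probability would be at most $1/M+mK_k/M^2\le2/M$. By (1),
$$I(Q;W)\ge0.8\log(M/2)-\log2>0.4\log M\ge\frac{\mathrm{Ent}(Q)}{5k}.$$
This contradicts (3) and proves Theorem 6. ∎

## 6. Covers, bicliques and algorithms

Put $a=1/(30k)$. In this section $\mu$ and $\nu$ are uniform, and $|\Gamma|$ denotes the product measure of a rectangle $\Gamma$. A *fractional cover* of $E$ assigns weights $\lambda_\Gamma\ge0$ to rectangles so that every pair in $E$ receives total weight at least one.

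**Proposition 7.** There is $\beta_D>0$ such that every $D$-dimensional relation $E$ has a fractional cover with
$$\sum_\Gamma\lambda_\Gamma|\Gamma|^{1-a}\le1$$
in which $E$ has density at least $\beta_D$ inside every rectangle used.

*Proof.* Take a fractional cover minimizing this sum. The trivial cover shows that the minimum is at most one.

Suppose the minimum equals one. Linear programming duality gives a distribution $\pi$ on $E$ with $\pi(\Gamma)\le|\Gamma|^{1-a}$ for all rectangles. We show that $\pi$ is spread.

Given $\rho$, let $f=\rho_1/\mu$ and $g=\rho_2/\nu$. Put $A_0=\mathcal X$ and $A_i=\{f\ge2^i\}$ for $i\ge1$. Then $\mu(A_i)\le2^{-i}$ and $f^{1-2a}\le2\sum_{i\ge0}2^{i(1-2a)}\mathbf 1_{A_i}$. Treating $g$ in the same way gives
$$\mathbb E_\pi(fg)^{1-2a}\le4\Big(\sum_{i\ge0}2^{-ia}\Big)^2=:e^\gamma.$$
The variational formula for relative entropy yields $(1-2a)\,\mathbb E_\rho\log(fg)\le\mathrm{KL}(\rho\|\pi)+\gamma$. So $(\pi;\mu,\nu)$ is $(2a,\gamma)$-spread. By Theorem 6, $E$ has density at least some $\beta_D>0$.

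Therefore every $D$-dimensional relation of density below $\beta_D$ has minimum strictly below one. If an optimal cover used a rectangle in which $E$ had density below $\beta_D$, we could replace that rectangle by a cheaper cover of its part of $E$. ∎

### Proof of Theorem 2

On a finite point set we may take all halfspaces to be open. The incidence relation $E$ is then $D$-dimensional with $D=d+1$. For the cover in Proposition 7,
$$p\le\sum_\Gamma\lambda_\Gamma|\Gamma|\le\max_{\lambda_\Gamma>0}|\Gamma|^a.$$
So some rectangle $A\times B$ has measure at least $p^{1/a}$ and $E$-density at least $\beta_D$.

Apply Lemma 3 to $B$, with a constant $s$ satisfying $K_Ds^{-1/D}\le\beta_D/2$. Consider the pairs $(x,w)\in E\cap(A\times B)$ for which the halfspace of $x$ does not split the class of $w$. They make up at least a $\beta_D/2$ fraction of $A\times B$, and they form at most $s$ rectangles contained in $E$. One of these has measure $\Omega_d(p^{1/a})$.

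For small enough $\alpha$ we have $a\ge\varepsilon_d$, which proves the first assertion. In a $K_{t,t}$-free graph, every complete rectangle has measure less than $t/n$, which proves the second. ∎

### Proof of Theorem 1

We first compute the minimum inner product between two sets of at most $n$ points in $\mathbb R^d$. Put $D=d+1$, remove duplicates, and assume $n$ is large. The algorithm maintains the smallest inner product $z$ seen so far. It processes a pair of subsets $(S_1,S_2)$ as follows, starting with the input sets.

1. If $|S_1||S_2|\le n^{3/2}$, examine all pairs and return. Otherwise both sets have size at least $\sqrt n$.
2. Use (P) to partition each set into $\Theta(s)$ classes of relative size $\Theta(1/s)$, where $s$ is a large constant depending on $d$. Intersect the closure of each simplex with a bounding box of the input. List the vertices of each resulting polytope, padding the lists by repetition to a common length $O_d(1)$.
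3. Choose one input point from each class, and update $z$ using all pairs of these representatives.
4. Call a pair of classes *live* if some pair of their vertices has inner product below $z$. Cover the live pairs by $O(1)$ rectangles $S_1'\times S_2'$, whose sides are unions of classes, so that
$$\sum\Big(\frac{|S_1'||S_2'|}{|S_1||S_2|}\Big)^{1-a/2}\le\frac12.\tag{7}$$
5. Recurse on these rectangles.

*Correctness.* By bilinearity, a pair of classes that is not live contains no inner product below $z$. Since $z$ never increases, such a pair can be discarded.

*Existence of the cover.* Fix a representative $q$ from $S_2$. The hyperplane $\langle\cdot,q\rangle=z$ crosses an $O_d(s^{-1/d})$ fraction of the simplices of $S_1$. Every other simplex contains a representative with inner product at least $z$, so all its listed vertices $v$ satisfy $\langle v,q\rangle\ge z$.

Next fix a vertex $v$ on the $S_1$ side. The hyperplane $\langle v,\cdot\rangle=z$ crosses an $O_d(s^{-1/d})$ fraction of the simplices of $S_2$. If a simplex is not crossed and its representative satisfies $\langle v,q\rangle\ge z$, then so do all its listed vertices. For a zero vector $q$ or $v$, the function is constant and the same conclusions hold.

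Hence the relation "inner product below $z$" between the two vertex lists has density $O_d(s^{-1/d})$. It is $D$-dimensional, so Proposition 7 applies. The density condition there forces every rectangle used to have measure $O_d(s^{-1/d})$.

Enlarge each of these rectangles to whole classes. This multiplies its measure by $O_d(1)$ and gives a fractional cover of the live pairs whose cost in (7) is $O_d(s^{-a/(2d)})$. Greedy weighted set cover [Chv79] gives an integral cover at a further factor $O(\log s)$. Thus (7) holds once $s$ is large.

There are constantly many classes, with sizes within a factor two of each other on each side. So a suitable cover can be read from a finite table indexed by the pattern of live pairs.

*Running time.* Give a call the weight $(|S_1||S_2|)^{1-a/2}$. By (7), all calls together have weight at most $2n^{2-a}$.

A non-leaf call takes time $O_d(n)$, and its weight is at least $n$. A leaf takes time $O_d(|S_1||S_2|)$, which is $O_d(n^{3a/4})$ times its weight. The total time is therefore $O_d(n^{2-a/4})$.

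*The other problems.* Negating one set handles maximum inner product. The identity
$$|p-q|^2=\big\langle(p,|p|^2,1),\,(-2q,1,|q|^2)\big\rangle$$
reduces bichromatic closest pair and diameter to inner product problems in dimension $d+2$. Finally, a Euclidean minimum spanning tree can be computed within a factor $O(\log^dn)$ of the time for bichromatic closest pair [AESW91]. Choosing $\alpha$ small enough absorbs these losses. ∎
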